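\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setlist[enumerate]{label=(\textit{\roman*})}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathcal H}
\newcommand{\En}{\mathcal E}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\les}{\lesssim}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}

\begin{document}

\title[Scattering for non-radial NLS]{Almost sure scattering at and below mass regularity for non-radial Schrödinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
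We study $i\partial_\tau u+\Delta u=|u|^{p-1}u$ on $\R^d$, with $d\ge2$ and $1+\frac2d<p\le1+\frac4d$, for Gaussian data whose covariance is a power of the harmonic oscillator. No symmetry or smallness is assumed. Leaving aside the planar cubic equation, we prove almost sure global existence and scattering at mass regularity and in a range of negative regularities. For $d\ge4$ this range is optimal: scattering holds exactly when the data lie in $L^{2p}$, and otherwise there is not even a local solution which is an $L^2$ perturbation of the free wave.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the large time behaviour of the defocusing equation
\begin{equation}\label{NLS}\tag{NLS}
i\partial_\tau u+\Delta u=F(u),\qquad F(u):=|u|^{p-1}u,\qquad(\tau,x)\in\R\times\R^d,
\end{equation}
under the standing assumptions
\[
d\ge2,\qquad 1+\frac2d<p\le1+\frac4d .
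\]
At the upper endpoint, the scaling of the equation preserves the conserved mass $\|u\|_{L^2}^2$. At and below the lower endpoint, non-trivial solutions are not asymptotically free \cite{Bar}. Our data may have infinite mass, so we say that $u$ \emph{scatters} if $e^{-i\tau\Delta}u(\tau)-u(0)$ belongs to $L^2$ and converges in $L^2$ as $\tau\to\pm\infty$.

\subsection{Earlier work on scattering}

Tsutsumi and Yajima \cite{TY} proved scattering for data in $H^1$ with finite variance, and the convergence was upgraded to $H^1$ in \cite{BGTV}. Without a weight, the large data results closest to ours are probabilistic. Let $H=-\Delta+|x|^2$.

\begin{theorem}[Known results]\label{known}
Almost sure global existence and scattering hold in the following settings.
\begin{enumerate}
\item (Burq--Thomann \cite{BT}) $d=1$, $p>3$, and Gaussian data with covariance $H^{-1}$.
\item (Latocca \cite{Lat}) $2\le d\le10$, $1+\frac2d<p<1+\frac4d$, and radial Gaussian data with covariance $H^{-1}$.
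\item (Shen--Wu \cite{SW}) $1+\frac2d<p<1+\frac4d$, and an $L^2$ function randomised on spatial cubes whose side at distance $N$ from the origin is $N^{-a}$, with $a=a(d,p)$ large.
\end{enumerate}
\end{theorem}

The first two results continue \cite{BTT,Deng}. Their data miss $L^2$ by a logarithm, which is what is meant by \emph{mass regularity}. Their proofs use Gibbs-type measures, and this is the reason for the radial assumption: on non-radial functions, $H^{-1}$ defines a field of infinite pointwise variance as soon as $d\ge2$. The data in (\textit{iii}) are non-radial but have finite mass. Non-radial Hermite series have been studied for odd integer powers, see \cite{PRT,BKVT}.

We remove both the radial assumption and the bound on the dimension from (\textit{ii}), we go below mass regularity, and for $d\ge4$ we find the exact threshold.

\subsection{Notation}

We write $\|\cdot\|_r$ for the norm of $L^r(\R^d)$, $(f,g)=\int f\bar g$ and $\jb{f,g}=\operatorname{Re}(f,g)$. The space $\HH^\theta$ has norm $\|H^{\theta/2}f\|_2$. The letter $D$ stands for any of the operators $\partial_j,x_j$, so that $\|f\|_{\HH^1}^2=\sum_D\|Df\|_2^2$. We put $\Pi_M=\mathbf 1_{H\le M^2}$. The numbers $N,L\ge1$ are dyadic. The derivatives $F',F''$ are taken in the real sense. For an interval $J$,
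\[
\mathcal X(J):=C(J;L^2)\cap L^{q_0}_{\rm loc}(J;L^{p+1}),\qquad q_0=\tfrac{4(p+1)}{d(p-1)} .
\]
Equations are understood in the sense of distributions. In pathwise estimates, implicit constants may depend on the realisation of the data.

\subsection{Main results}

Let $(e_k)_{k\in\mathbb N^d}$ be the Hermite basis, with $He_k=(2|k|+d)e_k$, and let $\mathfrak g_k$ be independent standard complex Gaussian variables. We denote by $\mu_s$ the law of
\[
u_0=\sum_{k\in\mathbb N^d}(2|k|+d)^{-\frac{d+s}2}\,\mathfrak g_k\,e_k .
\]
Almost surely, $u_0\in\HH^{s'}$ if and only if $s'<s$. Thus $\mu_0$ is the non-radial measure at mass regularity, and the mass is infinite for every $s\le0$. The variance of $u_0(x)$ is finite if and only if $s>-\frac d2$, which we always assume. Set
\[
\sigma=s+\frac d2,\qquad\kappa=p\sigma-\frac d2,\qquad
s_*=\begin{cases}-\dfrac{d(p-1)}{2p}&\text{if }d\ge4,\\[6pt]-\frac12&\text{if }d=3,\\[2pt]-\frac1{3000}(p-2)^2(3-p)&\text{if }d=2.\end{cases}
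\]

\begin{theorem}[Almost sure scattering]\label{main}
Assume $(d,p)\ne(2,3)$, so that $s_*<0$, and let $s>s_*$. There are $\delta,\nu>0$ such that the following holds for $\mu_s$-almost every $u_0$ and every $h\in\HH^1$.
\begin{enumerate}
\item Equation \eqref{NLS} has a unique solution $u\in e^{i\tau\Delta}u_0+\mathcal X(\R)$ with $u(0)=u_0+h$. Moreover $u-e^{i\tau\Delta}u_0\in C(\R;\HH^\theta)$ for all $0\le\theta<\min\{1,\kappa\}$.
\item There are $u_\pm\in\HH^\delta$ such that, for $\pm\tau\ge0$,
\[
\|e^{-i\tau\Delta}u(\tau)-(u_0+u_\pm)\|_{\HH^\delta}+\|u(\tau)-e^{i\tau\Delta}(u_0+u_\pm)\|_{\HH^\delta}\le C(u_0,h)\jb\tau^{-\nu}.
\]
\end{enumerate}
\end{theorem}

\begin{theorem}[Non-existence at and below the threshold]\label{neg}
Let $-\frac d2<s\le-\frac{d(p-1)}{2p}$. For $\mu_s$-almost every $u_0$, there is no interval $J$ of positive length on which \eqref{NLS} has a solution in $e^{i\tau\Delta}u_0+\mathcal X(J)$.
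\end{theorem}

\begin{remark}
The conditions $s>-\frac{d(p-1)}{2p}$, $\kappa>0$, and $u_0\in L^{2p}$ almost surely are equivalent, by Lemma~\ref{gauss}~(\textit{i}) and Fernique's theorem. For $d\ge4$ the two theorems therefore decide every $s>-\frac d2$, including the endpoint. At $s=0$ we have $\kappa>1$, so the nonlinear part has every regularity below $1$. In the radial setting, \cite{Lat} obtains regularities below $\frac12$.
\end{remark}

\begin{remark}
For $d=2,3$ we do not reach the threshold of Theorem~\ref{neg}, and the range $-\frac{d(p-1)}{2p}<s\le s_*$ is not decided here. We have not optimised $s_*$ when $d=2$. The measures $\mu_s$ give no weight to radial functions, so Theorem~\ref{main} says nothing about the particular measure of \cite{Lat}. Unlike \cite{Lat}, we prove no tail estimate for $C(u_0,h)$.
\end{remark}

\subsection{Strategy of the proof and organisation of the paper}

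As in \cite{BTT,BT,Lat}, we apply the lens transform (Appendix~\ref{lens}). It turns \eqref{NLS} for $\tau\ge0$ into
\begin{equation}\label{HNLS}\tag{HNLS}
i\partial_tv=Hv+c(t)F(v),\qquad t\in I:=[0,\tfrac\pi4),
\end{equation}
where
\[
\varrho(t)=\cos2t,\qquad c=\varrho^{-\alpha},\qquad\alpha=2-\tfrac d2(p-1)\in[0,1).
\]
The function $c\ge1$ is non-decreasing and integrable on $I$. We write
\[
z(t)=e^{-itH}u_0,\qquad\mathcal If(t)=-i\int_0^tc(t')e^{-i(t-t')H}f(t')\dd t' .
\]

\subsubsection{The approximate solution}
Heuristically, the part of $z$ at distance $N$ from the origin of phase space has $L^2$ norm $N^{-s}$ and amplitude $N^{-\sigma}$. The nonlinearity turns its phase by $N^{-\sigma(p-1)}$, which produces a correction of size $N^{-\kappa}$ in $L^2$. This explains the threshold. It also shows that $v-z$ cannot be expected to have finite energy when $\kappa<1$.

For $d\ge3$ we therefore subtract a better approximation $U=Z+Y$. We write $z$ as a white noise superposition of wave packets, and obtain $Z$ by rotating each packet by its mean-field phase. At each time, $Z$ has exactly the law of $u_0$. What is left of $F(Z)$ is orthogonal to the first Wiener chaos, and its Duhamel integral $Y$ gains a factor $N^{-1}$. This is just what is needed to reach $\HH^1$ for all $\kappa>0$. A martingale decomposition gives pointwise bounds on $Y$ although $F$ is not smooth.

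Absorbing resonant terms into the linear evolution is an idea found in \cite{Bou,Bri,DNY}, and subtracting higher order terms is used in \cite{BOP}. The wave packet representation is Glauber's \cite{Gla}.

\subsubsection{Energy and scattering}
We control $v-U$ by an energy estimate in the manner of Burq and Tzvetkov \cite{BTz}. For $p>2$ we add a correction term of the type introduced by Oh and Pocovnicu \cite{OP}. Scattering then follows from a quantitative form of the argument of \cite{TY}. Shen and Wu \cite{SW} already combined that argument with an energy estimate for the nonlinear remainder. The obstruction in Theorem~\ref{neg} is a divergent resonant term, as in \cite{GO} on the circle.

\subsubsection{Organisation of the paper}
Section~\ref{s2} describes the measures, Section~\ref{s3} constructs $U$, and Section~\ref{s4} contains the energy estimates. The theorems are proved in Section~\ref{s5}. The appendices concern $H$ and the lens transform.

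\section{The harmonic oscillator and Gaussian measures}\label{s2}

\subsection{Wave packets}

Put $\beta=s+d=\sigma+\frac d2$. For $\zeta=(y,\xi)\in\R^{2d}$ let
\[
\varphi_\zeta(x)=\pi^{-\frac d4}e^{i\xi\cdot(x-\frac y2)-\frac12|x-y|^2}=e^{-|\zeta|^2/4}\sum_k\frac{(y+i\xi)^k}{\sqrt{2^{|k|}k!}}\,e_k(x).
\]
The expansion shows that $e^{-itH}\varphi_\zeta=e^{-idt}\varphi_{\zeta(t)}$, where $y(t)+i\xi(t)=e^{-2it}(y+i\xi)$. Integrating in polar coordinates, it also gives, for $r\ge0$,
\[
\jb{e^{-rH}f,f}=\frac{e^{rd}}{(2\pi)^d}\int e^{-(e^{2r}-1)|\zeta|^2/2}\,|(f,\varphi_\zeta)|^2\dd\zeta .
\]
Since $H^{-\beta}=\Gamma(\beta)^{-1}\int_0^\infty r^{\beta-1}e^{-rH}\dd r$, we obtain
\[
\|H^{-\frac\beta2}f\|_2^2=\int n(\zeta)|(f,\varphi_\zeta)|^2\dd\zeta,\qquad
n(\zeta)=\int_0^\infty\frac{r^{\beta-1}e^{rd}}{(2\pi)^d\Gamma(\beta)}e^{-(e^{2r}-1)|\zeta|^2/2}\dd r .
\]
The function $n$ is radial and locally integrable, and $n(\zeta)\sim|\zeta|^{-2\beta}$ for $|\zeta|\ge1$.

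\subsection{Measures}

Let $W$ be a complex white noise on $\R^{2d}$, defined on a standard probability space $\Omega$. For a real deterministic phase $\Theta(t,\zeta)$ and a radial Borel set $B$, define
\begin{equation}\label{ZB}
Z_B(t,x)=\int_B\sqrt{n(\zeta)}\,e^{-i\Theta(t,\zeta)}\,(e^{-itH}\varphi_\zeta)(x)\dd W(\zeta).
\end{equation}
We write $z_B$ when $\Theta=0$, and omit $B$ when $B=\R^{2d}$. The subscripts $L$, ${\le}L$, ${>}L$ refer to the sets $\{\frac L2<|\zeta|\le L\}$ (the unit ball if $L=1$), $\{|\zeta|\le L\}$, $\{|\zeta|>L\}$.

Fields attached to disjoint sets are independent. For fixed $t$, the joint law of the $Z_B(t)$ depends neither on $t$ nor on $\Theta$, because white noise is invariant under rotations and under multiplication by unimodular functions.

The variable $u_0:=z(0)$ has law $\mu_s$, and $z=e^{-itH}u_0$. It is enough to prove the theorems almost surely on $\Omega$. Indeed, the image under $u_0$ of a Borel set of probability one is analytic, hence $\mu_s$-measurable of measure one.

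\subsection{Probabilistic estimates}

From \eqref{ZB},
\begin{equation}\label{var}
\begin{aligned}
\E|Z_B(t,x)|^2&=\pi^{-\frac d2}\int_Bn(\zeta)e^{-|x-y|^2}\dd\zeta,\\
\E|x^j\partial^kZ_B(t,x)|^2&\les\int_Bn(\zeta)\jb\zeta^{2|j|+2|k|}e^{-\frac12|x-y|^2}\dd\zeta .
\end{aligned}
\end{equation}
Let $\mathcal A_1=\{|x|\le2\}$ and $\mathcal A_N=\{\frac N2\le|x|\le2N\}$ for $N\ge2$.

\begin{lemma}\label{gauss}
\begin{enumerate}
\item We have $\E|Z(t,x)|^2\sim\jb x^{-2\sigma}$. The function $m:=\E|Z|^{p+1}/\E|Z|^2$ satisfies $m\sim\jb x^{-\sigma(p-1)}$ and $|\nabla m|\les\jb x^{-\sigma(p-1)-1}$. If $\sigma>1$, then $\E|\nabla Z(t,x)|^2\les\jb x^{2-2\sigma}$.
\item For each $\eps>0$ there is a random variable $K_\eps$, with all moments finite, such that for all $t,x,L$,
\[
|z_L|+L^{-1}|Dz_L|\le K_\eps L^{\eps-\sigma}\jb{x/L}^{-d-1}.
\]
In particular $\sup_t\|z(t)\|_r$ has all moments finite if $\max\{1,\frac d\sigma\}<r\le\infty$. So does $\sup_t\|Dz(t)\|_\infty$ if $\sigma>1$.
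\item If $L\ge16N$ and $x\in\mathcal A_N$, then $\E|Z_L|^2\sim\E|Z_{>L}|^2\sim L^{-2\sigma}$ and $\E|Z_{\le L}|^2\sim N^{-2\sigma}$. For $\phi$ supported in $\mathcal A_N$,
\[
\E|(Z_L,\phi)|^2\les L^{-2\beta}\|\phi\|_2^2,\qquad\E|(Z_{\le L},\phi)|^2\les N^{-2\beta}\|\phi\|_2^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(\textit{i}) By Mehler's formula,
\[
\E|Z(t,x)|^2=\Gamma(\beta)^{-1}\int_0^\infty r^{\beta-1}(2\pi\sinh2r)^{-\frac d2}e^{-|x|^2\tanh r}\dd r .
\]
This is $\sim\jb x^{-2\sigma}$, with gradient $O(\jb x^{-2\sigma-1})$, and $m$ is a constant multiple of its power $\frac{p-1}2$. The last claim follows from \eqref{var}.

(\textit{ii}) Let $f$ be $\jb{x/L}^{d+1}z_L$ or $\jb{x/L}^{d+1}L^{-1}Dz_L$. By \eqref{var} and $i\partial_tz_L=Hz_L$, the Gaussian variables $f$, $L^{-1}\nabla f$ and $L^{-2}\partial_tf$ are $O(L^{-\sigma}\jb{x/L}^{-d-1})$ in every $L^q(\Omega)$. The rescaled Sobolev inequality on $[0,\pi]\times\R^d$ gives $\|\sup|f|\|_{L^q(\Omega)}\les L^{-\sigma+(2d+2)/q}$ for $q>d+1$. Take $q$ large and sum over $L$, noting that $|f|$ is $\pi$-periodic in $t$.

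(\textit{iii}) The variances follow from \eqref{var}. The next bound follows from $\int|(\phi,\varphi_\zeta)|^2\dd\zeta=(2\pi)^d\|\phi\|_2^2$. The last one follows from $\|H^{-\beta/2}\phi\|_2\les\|\jb x^{-\beta}\phi\|_2$.
\end{proof}

We use three classical Gaussian inequalities, see \cite{Bog} for the first two and \cite[Lemma~1]{Arc} for the third.
\begin{itemize}
\item[(G1)] The variance of a functional of $W$ is at most a constant times the mean square of its Cameron--Martin gradient.
\item[(G2)] Let $X$ be a centred Gaussian element of a Hilbert space with $\E|(X,\phi)|^2\le b^2\|\phi\|^2$ for all $\phi$. If $\Phi$ is $a$-Lipschitz, then $\|\Phi(X)-\E\Phi(X)\|_{L^q(\Omega)}\le C_qab$ for $q<\infty$.
\item[(G3)] Let $X,X'$ be jointly Gaussian vectors such that the correlation between any linear form in $X$ and any linear form in $X'$ is at most $\rho$. If $\Phi(X)$ is orthogonal to the chaoses of order $0$ and $1$, then $|\E\,\Phi(X)\Phi'(X')|\le\rho^2\|\Phi(X)\|_{L^2(\Omega)}\|\Phi'(X')\|_{L^2(\Omega)}$.
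\end{itemize}

\section{The probabilistic approximate solution}\label{s3}

In this section $d\ge3$ and $s>s_*$. Equivalently, $d\ge3$ and $\sigma>\max\{1,\frac d{2p}\}$. In particular $\kappa>0$.

\begin{proposition}\label{approx}
Almost surely there are functions $g(t,x)$ and $A(t)\ge1$ with
\begin{equation}\label{Aint}
\int_I\varrho^{-b}\big(A+\|g\|_{\HH^\theta}\big)\dd t<\infty\qquad\text{for all }b<1,\ \theta<\min\{1,\kappa\},
\end{equation}
such that $U:=z+\mathcal Ig$ and $R:=F(U)-g$ have the following properties.
\begin{enumerate}
\item For almost every $t$,
\[
\|U\|_\infty^2+\|DU\|_\infty^2+\|F(U)\|_2+\|R\|_{p+1}+c^{-\frac12}\|R\|_{\HH^1}\le A .
\]
\item If $p\le2$, then for almost every $t$ and all $\phi\in\HH^1$,
\[
\|(F'(U+\phi)-F'(U))\nabla U\|_2\le A\,(\sqrt c+\|\phi\|_{\HH^1}).
\]
\item If $p>2$, then $\sup_I\|U\|_{p+1}<\infty$.
\end{enumerate}
\end{proposition}

\subsection{The resonant part}

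In \eqref{ZB} we now choose $\Theta(t,\zeta)=\int_0^tc(t')m(y(t'))\dd t'$. Set
\[
\mathcal R_0(t,x)=\int\sqrt n\,\big(m(y(t))-m(x)\big)e^{-i\Theta}(e^{-itH}\varphi_\zeta)(x)\dd W(\zeta).
\]
Lemma~\ref{gauss} gives $|m(y)-m(x)|+|\nabla m(x)|\les\jb y^{-\sigma(p-1)-1}\jb{x-y}^C$. Since $\sigma>1$ and $2\sigma p>d$,
\begin{equation}\label{R0}
\E\|\mathcal R_0(t)\|_{\HH^1}^2\les\int n(\zeta)\jb\zeta^2\jb y^{-2\sigma(p-1)-2}\dd\zeta\les\int\jb y^{-2\sigma p}\dd y<\infty .
\end{equation}
Likewise $\int n(\zeta)m(y)^2\dd\zeta<\infty$. Writing $e^{-i\Theta}-1$ as the integral of its time derivative and using the stochastic Fubini theorem, we get
\begin{equation}\label{Zeq}
Z=z+\mathcal I(mZ+\mathcal R_0).
\end{equation}

\subsection{Decomposition of the non-resonant part}

Let $Q$ be the orthogonal projection of $L^2(\Omega)$ onto the chaoses of order at least $2$. Let $\E_L$ be the conditional expectation given the noise in $\{|\zeta|\le L\}$. These projections commute with each other and with operators in $x$. By gauge invariance, $QF(Z)=F(Z)-mZ$.

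Fix a smooth $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $(\chi_N)$ be the associated dyadic partition of unity on $\R^d$, with $\chi_N$ supported in $\mathcal A_N$. For a small $\eps\in(0,1)$, to be fixed later, truncate $F$ at small and large amplitudes:
\[
F_N(w)=F(w)\big[\chi(N^{\sigma-\eps}|w|)-\chi(N^{\sigma+\frac1p}|w|)\big].
\]
Then $F_N$ is smooth, and
\begin{equation}\label{FN}
\|F_N'\|_\infty\les a_N:=N^{(\eps-\sigma)(p-1)},\qquad\|\partial^jF_N\|_\infty\les_jN^{(\sigma+\frac1p)j}\quad(j\ge0).
\end{equation}
Also $QF_N(Z)=F_N(Z)-m_N(x)Z$ with $|m_N|\les a_N$.

Let $L_N=16N^{C_1}$, where the integer $C_1$ is large and independent of $\eps$. For $16N\le L\le L_N$ define
\begin{gather*}
f_{N,L}=\chi_N\,Q(\E_L-\E_{L/2})F_N(Z),\\
\ell=\frac LN,\qquad\lambda=\max\big\{\ell,\min\{\ell^\sigma,N^{\frac1p}\}\big\},\qquad M=N^{1+\eps}\lambda .
\end{gather*}
For the first value $L=16N$, we agree that $\E_{L/2}$ means $\E$, that $Z_L$ means $Z_{\le L}$, and that $Z_{\le L/2}=0$. The bounds on $Z_L$ in Lemma~\ref{gauss}~(\textit{iii}) remain true with this convention. For each $N$ there are $O(1+\log N)$ values of $L$. Since $\sigma>1$,
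\begin{equation}\label{lambda}
\lambda\le\ell^\sigma,\qquad\lambda/\ell\le N^{\frac1p(1-\frac1\sigma)} .
\end{equation}
For the second inequality, bound the minimum by the geometric mean with weights $\frac1\sigma$ and $1-\frac1\sigma$.

\begin{lemma}\label{rem}
If $\eps$ is small, then $\mathcal R_1:=F(Z)-mZ-\sum_{N,L}\Pi_Mf_{N,L}$ is bounded in $L^2(\Omega;\HH^1)$, uniformly in $t$.
\end{lemma}

\begin{proof}
We have
\[
\mathcal R_1=\sum_N\Big[Q\chi_N(F-F_N)(Z)+Q(1-\E_{L_N})\chi_NF_N(Z)+\sum_L(1-\Pi_M)f_{N,L}\Big].
\]
We estimate the three terms in $L^2(\Omega;\HH^1)$, where $Q$ and $\E_L$ are orthogonal projections.

\emph{First term.} On $\mathcal A_N$, the variable $Z$ is a complex Gaussian of size $N^{-\sigma}$, and $\nabla Z$ is a Gaussian of size $O(N^{1-\sigma})$. The event $|Z|\ge N^{\eps-\sigma}$ contributes less than any power of $N^{-1}$. The event $|Z|\le2N^{-\sigma-1/p}$ has probability $O(N^{-2/p})$. By Hölder's inequality it contributes at most
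\[
CN^{\frac d2}\,N^{-(\sigma+\frac1p)(p-1)}\,N^{1-\sigma}\,N^{-\frac1p+\eps}=CN^{\eps-\kappa}.
\]

\emph{Second term.} It is bounded by the norm of $\chi_N(F_N(Z)-F_N(Z_{\le L_N}))$. By \eqref{var} and \eqref{FN} this is $O(N^CL_N^{1-\sigma})$, which is $O(N^{-1})$ if $C_1$ is large.

\emph{Third term.} Write $\E_LF_N(Z)=\Psi(Z_{\le L},\varsigma)$, where $\varsigma(x)^2=\E|Z_{>L}(x)|^2$ and $\Psi(w,b)=\E F_N(w+b\,\mathfrak g)$, with $\mathfrak g$ a standard complex Gaussian. To differentiate $\Psi$, we may differentiate either $F_N$ or the Gaussian density. Since $\varsigma\sim L^{-\sigma}$ on $\mathcal A_N$, this gives
\[
|\partial^j\Psi(\cdot,\varsigma)|\les_j\min\{N^{\sigma+\frac1p},L^\sigma\}^j .
\]
By \eqref{var}, the derivatives of order $k\ge1$ of $Z_{\le L}$ and of $\varsigma$ are $O(N^{1-\sigma}L^{k-1})$ on $\mathcal A_N$, in every $L^q(\Omega)$. The chain rule therefore bounds the derivatives of order $k$ of $\E_LF_N(Z)$ in $L^2(\Omega)$ by
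\[
C_k\sum_{j=0}^k\big(N\min\{N^{\frac1p},\ell^\sigma\}\big)^jL^{k-j}\les_k(N\lambda)^k .
\]
The same bound holds for $\E_{L/2}F_N(Z)$. Hence $\|f_{N,L}\|_{L^2(\Omega;\HH^k)}\les_kN^{d/2}(N\lambda)^k$, and
\[
\|(1-\Pi_M)f_{N,L}\|_{L^2(\Omega;\HH^1)}\les_kN^{\frac d2+1}\lambda\,N^{-\eps(k-1)} .
\]
Since $\lambda\les N^{C_1}$, this is $O(N^{-1})$ for large $k$. All three bounds are summable if $\eps<\kappa$.
\end{proof}

\subsection{Estimates for the corrector}

Define $Y_{N,L}=\mathcal I(\Pi_Mf_{N,L})$ and $Y=\sum_{N,L}Y_{N,L}$.

\begin{lemma}\label{Y}
If $\eps$ is small, then $\|Y(t)\|_2+\|Y(t)\|_\infty+\|DY(t)\|_\infty$ is bounded in $L^q(\Omega)$ for every $q<\infty$, uniformly in $t\in I$. Moreover $\E\|Y(t)\|_{\HH^1}^2\les c(t)$.
\end{lemma}

\begin{proof}
At each point $(t,x)$, the variable $f_{N,L}$ is a function of the independent variables $Z_{\le L/2}$ and $Z_L$. It is $O(a_N)$-Lipschitz in the second one, and its mean with respect to the second one is zero. We condition on $Z_{\le L/2}$ and apply (G2), first in $\mathbb C$ and then in $L^2(\mathcal A_N)$. By Lemma~\ref{gauss}~(\textit{iii}),
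\begin{equation}\label{conc}
\|f_{N,L}(t,x)\|_{L^q(\Omega)}\les a_NL^{-\sigma},\qquad\|(f_{N,L}(t),\phi)\|_{L^q(\Omega)}\les a_NL^{-\beta}\|\phi\|_2 .
\end{equation}
The first bound gives $\|Y_{N,L}\|_{L^q(\Omega;L^2)}\les N^{(p-1)\eps-\kappa}$, which is summable.

\emph{Pointwise bounds.} Let $D^k$ denote a product of $k\le2$ operators $D$. Let $\omega(x)$ be the norm of the linear form $f\mapsto D^k\Pi_Mf(x)$ on $L^2$. By Appendix~\ref{tech}, $\|\omega\|_\infty\les M^{k+d/2}$ and $\|\omega\|_2\les M^{k+d}$. The second bound in \eqref{conc} and Minkowski's inequality give, for $q\ge2$,
\[
\|D^kY_{N,L}(t)\|_{L^q(\Omega\times\R^d)}\les a_NL^{-\beta}\|\omega\|_q\les a_NL^{-\beta}M^{k+\frac d2+\frac dq}.
\]
Now use $\|f\|_\infty\les M^{d/q}(\|f\|_q+M^{-1}\|\nabla f\|_q)$ with $q$ so large that $M^{2d/q}\les N^\eps$. We obtain
\begin{align*}
\big\|\,\|Y_{N,L}\|_\infty+\|DY_{N,L}\|_\infty\big\|_{L^q(\Omega)}
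&\les N^{C\eps}N^{1-\sigma p}\,\lambda\ell^{-\sigma}(\lambda/\ell)^{\frac d2}\\
&\les N^{C\eps-\sigma(p-1)} .
\end{align*}
The last step uses \eqref{lambda} and $\frac d{2p}(1-\frac1\sigma)\le\sigma-1$. This bound is summable.

\emph{The $\HH^1$ bound.} Write $f=f_{N,L}$. For two points $(t_1,x_1)$ and $(t_2,x_2)$ with $x_1,x_2\in\mathcal A_N$, let $\rho_1$ and $\rho_2$ be the complex correlation coefficients of the values of $Z_{\le L/2}$ and of $Z_L$, respectively. We put $\rho_1=0$ if $L=16N$. Since $f$ lies in the range of $Q$, (G3) and \eqref{conc} give
\[
\big|\E f(t_1,x_1)\overline{f(t_2,x_2)}\big|\les a_N^2L^{-2\sigma}(|\rho_1|^2+|\rho_2|^2).
\]
By the Cauchy--Schwarz inequality and Lemma~\ref{gauss}~(\textit{iii}), for $\phi$ supported in $\mathcal A_N$,
\[
\big|\E\,(Z_L(t_1),\phi)\overline{Z_L(t_2,x_2)}\big|\les L^{-\beta-\sigma}\|\phi\|_2 .
\]
By duality, $\int_{\mathcal A_N}|\rho_2|^2\dd x_1\les L^{2\sigma-2\beta}=L^{-d}$. In the same way $\int_{\mathcal A_N}|\rho_1|^2\dd x_1\les N^{-d}$. Therefore
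\[
\iint\big|\E f(t_1,x_1)\overline{f(t_2,x_2)}\big|\dd x_1\dd x_2\les a_N^2L^{-2\sigma}.
\]
The kernel of $e^{itH}$ is $O(|t|^{-d/2})$ for $|t|\le\frac\pi4$. Using also the trivial bound from \eqref{conc}, we find
\[
\big|\E\big(e^{it_1H}f(t_1),e^{it_2H}f(t_2)\big)\big|\les a_N^2L^{-2\sigma}\min\{N^d,|t_1-t_2|^{-\frac d2}\}.
\]
As $d\ge3$, the integral of the minimum in either variable is $O(N^{d-2})$. Schur's test yields
\[
\E\|Y_{N,L}(t)\|_{\HH^1}^2\les M^2a_N^2L^{-2\sigma}N^{d-2}\int_0^tc^2\les N^{2p\eps-2\kappa}c(t),
\]
where we used $\lambda\le\ell^\sigma$ and $\int_0^tc^2\le c(t)\int_Ic$. The square roots of these bounds are summable.
\end{proof}

\subsection{Proof of Proposition~\ref{approx}}

Fix $\eps$ as above and put
\[
U=Z+Y,\qquad g=F(Z)+\mathcal R_0-\mathcal R_1 .
\]
By \eqref{Zeq}, $U=z+\mathcal Ig$. The norm of $\chi_NF(Z)$ is $O(N^{-\kappa})$ in $L^2(\Omega;L^2)$ and $O(N^{1-\kappa})$ in $L^2(\Omega;\HH^1)$. By interpolation, \eqref{R0} and Lemma~\ref{rem}, $\E\|g(t)\|_{\HH^\theta}^2$ is bounded for $\theta<\min\{1,\kappa\}$. By Lemmas~\ref{gauss} and~\ref{Y}, all moments of
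\[
K(t)=1+\|Z\|_{2p}+\|Y\|_2+\|Z\|_\infty+\|Y\|_\infty+\sum_D\big(\|DZ\|_\infty+\|DY\|_\infty\big)
\]
are bounded uniformly in $t$.

When $p<2$, we also have to deal with the singularity of $F'$ at the zeros of $Z$. For $p-1<\vartheta<\frac p2$ put
\[
r=\frac2{1-\vartheta},\qquad\Xi(t)=\big\|\jb x^{-\vartheta}|Z|^{p-1-\vartheta}\nabla Z\big\|_r^{r/2}.
\]
A complex Gaussian has negative moments of all orders less than $2$, and $(\vartheta+1-p)r<2$. Hölder's inequality and Lemma~\ref{gauss} thus give
\[
\E\,\Xi^2\les\int\jb x^{r(1-\vartheta-\sigma(p-\vartheta))}\dd x .
\]
The integral converges if $1-\vartheta-\sigma(p-\vartheta)+\frac d2(1-\vartheta)<0$. At $\vartheta=\frac p2$ the left side is less than $1-\frac p2-\frac d4(p-1)<0$. We fix $\vartheta$ close enough to $\frac p2$. Since $|F'(w+w')-F'(w)|\les|w|^{p-1-\vartheta}|w'|^\vartheta$, the inequalities of Hölder and Young give
\begin{equation}\label{zeros}
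\|(F'(Z+f)-F'(Z))\nabla Z\|_2\les\Xi^{1-\vartheta}\|\jb xf\|_2^\vartheta\les\Xi+\|f\|_{\HH^1}\qquad(f\in\HH^1).
\end{equation}
For $p\ge2$ we set $\Xi=0$. The left side of \eqref{zeros} is then $O(K\|f\|_2)$ if $p=2$, and $O(K^{p-1}\|Y\|_2)$ if $p>2$ and $f=Y$.

With $C$ large, let
\[
A=CK^C\big(1+\Xi+c^{-\frac12}\|Y\|_{\HH^1}+\|\mathcal R_0\|_{\HH^1}+\|\mathcal R_1\|_{\HH^1}\big).
\]
Then $\E A(t)$ is bounded, and \eqref{Aint} follows from Fubini's theorem.

For (\textit{i}), write $R=F(U)-F(Z)-\mathcal R_0+\mathcal R_1$. We use $\HH^1\subset L^{p+1}$, the bound $|F(U)-F(Z)|\les K^{p-1}|Y|$, and \eqref{zeros} in the identity
\[
\nabla(F(U)-F(Z))=F'(U)\nabla Y+(F'(Z+Y)-F'(Z))\nabla Z .
\]

For (\textit{ii}), split $\nabla U=\nabla Z+\nabla Y$. The first part is controlled by \eqref{zeros} with $f=Y+\phi$ and with $f=Y$. The second part is bounded pointwise by $C|\phi|^{p-1}|\nabla Y|\les|\nabla Y|+K|\phi|$.

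In case (\textit{iii}) we have $d=3$, and Lemma~\ref{gauss} bounds $z$ in $L^{p+1}$. Since $p>2$, the exponent $\theta=\frac{3(p-1)}{2(p+1)}$ satisfies $\theta<p-\frac32<\min\{1,\kappa\}$. So $\mathcal Ig$ is bounded in $\HH^\theta\subset L^{p+1}$. \qed

\section{The energy and its evolution}\label{s4}

From now on the assumptions of Theorem~\ref{main} hold, $h\in\HH^1$, and we fix a realisation for which the conclusions of Lemma~\ref{gauss}~(\textit{ii}) and, if $d\ge3$, of Proposition~\ref{approx} hold. Note that $p<3$.

\subsection{The regularised equation}

Let $S=e^{-\eta H}$ with $0<\eta\le1$. All the estimates of this section are uniform in $\eta$. If $d\ge3$, then $U,g,R$ are given by Proposition~\ref{approx}. If $d=2$, we take $U=Sz$, $g=0$ and $R=F(U)$. Consider
\begin{equation}\label{reg}
i\partial_t\psi=H\psi+c\,S\big[F(U+\phi)-g\big],\qquad\phi:=S\psi,\qquad\psi(0)=Sh .
\end{equation}
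The nonlinearity is Lipschitz from bounded subsets of $L^2$ to every $\HH^k$, with constants locally integrable in time. So there is a local solution, absolutely continuous with values in every $\HH^k$, and it continues as long as $\|\psi\|_2$ is bounded.

Let $\iota=0$ if $p\le2$ and $\iota=1$ if $p>2$. Define
\[
\En=C_0+\frac1{2c}\|\psi\|_{\HH^1}^2+\frac1{p+1}\|\phi\|_{p+1}^{p+1}+\iota\jb{F(\phi),U}.
\]
When $\iota=1$, $U$ is bounded in $L^{p+1}$. Hence, for $C_0$ large,
\begin{equation}\label{coer}
\En\sim1+c^{-1}\|\psi\|_{\HH^1}^2+\|\phi\|_{p+1}^{p+1}.
\end{equation}

\begin{proposition}\label{energy}
The solution of \eqref{reg} exists on $I$, and $\En(t)\les\varrho(t)^{-\frac{1-\alpha}2}$.
\end{proposition}

Put $G=F(\phi)+\iota F'(\phi)U$ and $\mathcal N=F(U+\phi)-F(U)-G$, so that the bracket in \eqref{reg} is $G+\mathcal N+R$. The map $F'$ is globally Hölder of order $p-1$ if $p\le2$, and $F''$ is globally Hölder of order $p-2$ if $p>2$. Viewing $\mathcal N$ as a function of $(U,\phi)\in\mathbb C^2$, we get
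\begin{equation}\label{N}
|\partial_\phi\mathcal N|\les|U|^{p-1},\qquad|\mathcal N|\les|U|^{p-1}|\phi|,\qquad|\partial_U\mathcal N|\les|U|^{p-2}|\phi|\ \text{ if }p>2.
\end{equation}
If $p\le2$, then $\partial_U\mathcal N=F'(U+\phi)-F'(U)$.

The matrix $F'$ is symmetric, being the Hessian of $|w|^{p+1}/(p+1)$. So the gradient of $\En$ in $\psi$ is $c^{-1}(H\psi+cSG)$. Since $c'\ge0$, equation \eqref{reg} gives
\begin{equation}\label{dE}
\En'\le\jb{H\phi,-i(\mathcal N+R)}+c\jb{SG,-iS(\mathcal N+R)}+\iota\jb{F(\phi),-iHU-icg}.
\end{equation}
The last term is the pairing of $F(\phi)$ with $\partial_tU$. It makes sense because $F(\phi)$ and its first derivatives decay rapidly.

\subsection{Dimensions at least three}

By \eqref{coer}, \eqref{N} and Proposition~\ref{approx},
\[
\|\mathcal N+R\|_{\HH^1}\les A\sqrt{c\En},\qquad\|\mathcal N+R\|_{p+1}\les A\En^{\frac1{p+1}},\qquad\|G\|_{\frac{p+1}p}\les\En^{\frac p{p+1}} .
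\]
So the first two terms of \eqref{dE} are $O(cA\En)$. If $p>2$, then $\|g\|_{p+1}\les A$, which gives the same bound for the term containing $g$. In that case we also have $2<2(p-1)<p+1$, whence
\[
|\jb{F(\phi),iHU}|\les\sum_D\|DU\|_\infty\|D\phi\|_2\big\||\phi|^{p-1}\big\|_2\les A\sqrt{c\En}\,\big(\|\phi\|_2^2+\|\phi\|_{p+1}^{p+1}\big)^{\frac12}\les cA\En .
\]
Thus $\En'\les cA\En$. By \eqref{Aint} and Grönwall's lemma, $\En$ is bounded on $I$. This proves Proposition~\ref{energy} for $d\ge3$.

\subsection{Dimension two}

Here $2<p<3$ and $\alpha=3-p$. The function $Dz$ need not be bounded, and we compensate by local smoothing. Let
\[
\gamma=-s_*,\qquad b=\tfrac{p-2}4,\qquad\text{so that}\quad\sigma>1-\gamma,\quad\gamma\le\tfrac b{16}.
\]
Fix $T$ in the interval of existence, and let $P=1+\sup_{[0,T]}\|\psi\|_{\HH^1}$. Put $U_L=Sz_L$. By Lemma~\ref{gauss}~(\textit{ii}) and \eqref{comm}, there is $\eps>0$ such that
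\begin{equation}\label{UL}
\|U_L\|_r+L^{-1}\|DU_L\|_r\les L^{\frac2r+\gamma-1-\eps},\qquad2\le r\le\infty .
\end{equation}
In particular $U$ is bounded in $L^r$ for $2(p-1)\le r\le\infty$.

\emph{Step 1. Reduction.} The second term of \eqref{dE} is $O(c\En)$, as before. Integrate by parts in the other two. The terms of $\nabla(\mathcal N+R)$ in which the derivative falls on $\phi$, and the terms coming from $x\mathcal N$, contribute $O(c\En)$ by \eqref{N}. With $V=(|U|+|\phi|)^{p-1}$, we obtain $\En'\les c\En+\sum_LJ_L$, where
\[
J_L=\sum\Big|\int B\,\partial\phi^j\,\partial U_L^k\Big|+\int V\,|x\phi|\,|xU_L| .
\]
The sum is finite: $B$ is an entry of $F'(U+\phi)$ or of $F'(\phi)$, $\partial$ is a coordinate derivative, and the superscripts denote real components.

\emph{Step 2. Low frequencies.} The quantity $\|\psi\|_2^2+2\jb{\psi,z}$ is conserved, since its derivative is $2c\jb{-iF(U+\phi),U+\phi}=0$. As $u_0\in\HH^{-\gamma}$, we get $\|\psi\|_2^2\les1+\|\psi\|_2^{1-\gamma}P^\gamma$, and so $\|\psi\|_2\les P^\gamma$. Interpolation between $L^2$ and $L^{p+1}$ then gives $\|V\|_2\les P^\gamma\En^{\frac{p-2}{p-1}}$. Therefore
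\begin{equation}\label{low}
J_L\les L^\gamma P^\gamma\sqrt c\;\En^{1-\nu_0},\qquad\nu_0=\frac{3-p}{2(p-1)}>\frac{3-p}4 .
\end{equation}

\emph{Step 3. High frequencies.} Let $\Delta_af=f(\cdot+a)-f$ and
\[
[f]_{\theta,r}=\|\jb x^\theta f\|_r+\sup_{0<|a|\le1}|a|^{-\theta}\|\Delta_af\|_r .
\]
By \eqref{UL}, $[U]_{\theta,r}\les1$ if $0\le\theta\le1-\gamma-\frac2r$. Interpolating between $[\phi]_{1,2}\les P$ and the Sobolev inequalities, we have $[\phi]_{\theta,r}\les P$ if $2\le r<\infty$ and $0\le\theta<\frac2r$. Hölder's inequality now gives
\begin{align*}
\|\jb x^bV\|_2+[B]_{b,2}&\les\big([U]_{b,2(p-1)}+[\phi]_{b,2(p-1)}\big)^{p-1}\les P^{p-1},\\
[F(U+\phi)]_{\frac45,2}&\les\|V\|_2[U]_{\frac45,\infty}+\|V\|_{18}[\phi]_{\frac45,\frac94}\les P^p .
\end{align*}
The last norm controls that of $\HH^{3/4}$. By Duhamel's formula and Lemma~\ref{smooth}, the function $X(t)=\|\jb x^{-2}\phi(t)\|_{H^{5/4}}$ satisfies $\|X\|_{L^2(0,T)}\les P^p$.

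For $|a|\le L^{-1}$ we have $\|\jb x^{-2}\Delta_a\nabla\phi\|_2\les L^{-1/4}(P+X)$. Interpolating with the unweighted bound $\|\Delta_a\nabla\phi\|_2\les P$ yields
\[
\|\jb x^{-b}\Delta_a\nabla\phi\|_2\les L^{-\frac b8}(P+X).
\]
So $f=B\,\partial\phi^j$ satisfies $\|\Delta_af\|_1\les L^{-b/8}P^{p-1}(P+X)$. Let $\tilde f$ be a mollification of $f$ at scale $L^{-1}$. Then
\[
\Big|\int f\,\partial U_L^k\Big|\le\|f-\tilde f\|_1\|\nabla U_L\|_\infty+\|\nabla\tilde f\|_1\|U_L\|_\infty\les L^\gamma\sup_{|a|\le1/L}\|\Delta_af\|_1 .
\]
For the last term of $J_L$ we use $|xU_L|\les|x|^bL^{\gamma-b}$, which follows from \eqref{UL}. Altogether,
\begin{equation}\label{high}
\int_0^TJ_L\dd t\les L^{-\frac b{16}}P^5 .
\end{equation}

\emph{Step 4. Conclusion.} Use \eqref{low} for $L\le P^{80/b}$ and \eqref{high} for the other values of $L$. With $\En^*=\sup_{[0,T]}\En$ and $\nu_1=81\gamma/b$, Grönwall's lemma gives
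\[
\En^*\les1+P^{\nu_1}(\En^*)^{1-\nu_0}\les\big(c(T)\En^*\big)^{\frac{\nu_1}2}(\En^*)^{1-\nu_0}.
\]
Our choice of $\gamma$ ensures that $\nu_1\le\frac18(p-2)(3-p)\le\frac12(p-2)\nu_0$. Hence
\[
\En^*\les c(T)^{\nu_1/\nu_0}\le\varrho(T)^{-\frac{p-2}2}.
\]
Since $p-2=1-\alpha$, Proposition~\ref{energy} is proved. \qed

\section{Scattering}\label{s5}

\subsection{Scattering for (HNLS)}

On compact subintervals of $I$, the solutions of \eqref{reg} are bounded in $\HH^1$ and equicontinuous in $\HH^{-1}$. Along a sequence $\eta\to0$, they converge locally uniformly in $\HH^\theta$ for all $\theta<1$, and hence in $L^2\cap L^{p+1}$. We call the limit $\psi$. If $d=2$, then $Sz\to z$ in $L^{p+1}$, and from now on $U$ means $z$. We may pass to the limit in \eqref{reg}, locally in $L^1_t\HH^{-1}$. This gives
\begin{equation}\label{limit}
i\partial_t\psi=H\psi+c\,[F(U+\psi)-g],\qquad\psi(0)=h,\qquad c^{-1}\|\psi\|_{\HH^1}^2+\|\psi\|_{p+1}^{p+1}\les\varrho^{-\frac{1-\alpha}2}.
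\end{equation}
Thus $v=U+\psi$ solves \eqref{HNLS} with $v(0)=u_0+h$. By \eqref{Aint} and Strichartz estimates, $v-z=\mathcal Ig+\psi$ belongs to $\mathcal X(I)$, and to $C(I;\HH^\theta)$ for $\theta<\min\{1,\kappa\}$.

\begin{proposition}\label{scat}
Let $\delta=\frac1{16}\min\{1-\alpha,\kappa\}$. There is $u_+\in\HH^\delta$ such that
\[
\|e^{itH}v(t)-u_0-u_+\|_{\HH^\delta}\les\varrho(t)^{\frac{1-\alpha}8}.
\]
\end{proposition}

\begin{proof}
By \eqref{Aint}, $e^{itH}\mathcal Ig$ converges in $\HH^\delta$ at the rate $\varrho^{(1-\alpha)/2}$. It remains to treat $\psi$.

Let $t<t'$ lie in an interval on which $\varrho$ varies by a factor at most $2$, so that $t'-t\les\varrho$. Put $f=\psi(t')-\psi(t)$. We have
\[
|F(U+\psi)-g|\les|\psi|^p+|F(U)|+|g| .
\]
Moreover $\int_t^{t'}c\,(\|F(U)\|_2+\|g\|_2)\les\varrho^{(1-\alpha)/2}$, by Proposition~\ref{approx} if $d\ge3$ and by Lemma~\ref{gauss} if $d=2$. Pairing \eqref{limit} with $f$, we get
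\[
\|f\|_2^2=\int_t^{t'}\jb{\partial_t\psi,f}\les\varrho\cdot\varrho^{-\alpha}\varrho^{-\frac{1-\alpha}2}+\varrho^{\frac{1-\alpha}2}\|f\|_2 .
\]
So $\|f\|_2\les\varrho^{(1-\alpha)/4}$. We also have
\[
\|(e^{i(t'-t)H}-1)\psi(t)\|_2\les\varrho^{\frac12}\|\psi(t)\|_{\HH^1}\les\varrho^{\frac{1-\alpha}4}.
\]
Therefore $e^{it'H}\psi(t')-e^{itH}\psi(t)$ is $O(\varrho^{(1-\alpha)/4})$ in $L^2$. It is $O(\varrho^{-1/2})$ in $\HH^1$, and hence $O(\varrho^{(1-\alpha)/8})$ in $\HH^\delta$. Summing over the dyadic values of $\varrho$ ends the proof.
\end{proof}

\subsection{Proof of the main theorems}

Since $\mu_s$ is invariant under complex conjugation, it suffices to consider $\tau\ge0$.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $u$ be the inverse lens transform of $v$. Existence and regularity follow from the properties of $v$ and Appendix~\ref{lens}. Proposition~\ref{scat} and \eqref{conj} give (\textit{ii}) with $\nu=\frac{1-\alpha}{16}$, because $\varrho\sim\jb\tau^{-1}$ and $e^{i\tau\Delta}$ has norm $O(\jb\tau^\delta)$ on $\HH^\delta$.

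For uniqueness, let $e^{i\tau\Delta}u_0+w_j$, $j=1,2$, be two solutions that agree at the left endpoint of a compact interval $J$. The function $e^{i\tau\Delta}u_0$ is bounded by Lemma~\ref{gauss}. Strichartz estimates \cite{Caz} give
\[
\|w_1-w_2\|_{\mathcal X(J)}\les\Big(|J|+|J|^{\frac\alpha2}\sum_j\|w_j\|_{L^{q_0}(J;L^{p+1})}^{p-1}\Big)\|w_1-w_2\|_{\mathcal X(J)} .
\]
Hence $w_1=w_2$ on $J$ if $J$ is short, and uniqueness follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{neg}]
Now $\sigma>0$ and $\kappa\le0$. We test the equation against the free waves $\tilde z_L=L^{\sigma-d/2}z_L$. By \eqref{var}, $\E\|\tilde z_L\|_2^2\les1$. By Lemma~\ref{gauss}~(\textit{ii}), almost surely
\begin{equation}\label{small}
\sup_t\|\tilde z_L(t)\|_r\to0\quad\text{as }L\to\infty,\text{ for every }r>2 .
\end{equation}

Let $\Lambda_L(t)=(F(z(t)),\tilde z_L(t))$. Its law does not depend on $t$. Since $z_L$ and $z-z_L$ are independent Gaussian fields, $\E[F(z)\bar z_L]=m\,\E|z_L|^2$. For large $L$ it follows that
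\[
\E\Lambda_L=L^{\sigma-\frac d2}\int m\,\E|z_L|^2\dd x\gtrsim L^{-\kappa}\ge1 .
\]
Apply (G1) at $t=0$. The derivative falls either on $z$, whose covariance $H^{-\beta}$ is bounded on $L^2$, or on $z_L$. Using \eqref{var}, we find
\begin{align*}
\operatorname{Var}\Lambda_L&\les\E\big\||z|^{p-1}\tilde z_L\big\|_2^2+L^{2\sigma-d}\int_{\frac L2<|\zeta|\le L}n(\zeta)\,\E|(F(z),\varphi_\zeta)|^2\dd\zeta\\
&\les L^{-d}\int\jb x^{-2\sigma(p-1)}\jb{x/L}^{-d-1}\dd x\longrightarrow0 .
\end{align*}
So there is a deterministic sequence of values of $L$ along which $\int_Ic\,|\Lambda_L-\E\Lambda_L|\dd t\to0$ almost surely. By Fatou's lemma, almost surely $\tilde z_L(0)$ is bounded in $L^2$ along a further subsequence. By \eqref{small}, it tends weakly to $0$ there. Fix such a realisation and such a subsequence.

Suppose that a solution exists on some interval. After the lens transform, we have a solution $z+w$ of \eqref{HNLS} with $w\in\mathcal X([t_1,t_2])$, for some $t_1<t_2$ in $I$. Testing against $\tilde z_L$ gives
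\begin{multline*}
i\big(e^{it_2H}w(t_2)-e^{it_1H}w(t_1),\tilde z_L(0)\big)\\
=\int_{t_1}^{t_2}c\,\Lambda_L\dd t+\int_{t_1}^{t_2}c\,\big(F(z+w)-F(z),\tilde z_L\big)\dd t .
\end{multline*}
The left side tends to $0$. Choose $r>2$ so close to $2$ that $|z|^{p-1}$ is bounded in $L^{r^*}$, where $\frac1r+\frac1{r^*}=\frac12$. Then
\[
|(F(z+w)-F(z),\tilde z_L)|\les\|w\|_2\|\tilde z_L\|_r+\|w\|_{p+1}^p\|\tilde z_L\|_{p+1}.
\]
As $q_0\ge p$, the last integral tends to $0$ by \eqref{small}. But the real part of $\int_{t_1}^{t_2}c\,\Lambda_L\dd t$ is at least a positive constant for large $L$. This is a contradiction.
\end{proof}

\appendix

\section{Estimates for the harmonic oscillator}\label{tech}

The following facts are standard. For $\theta\ge0$, $\|f\|_{\HH^\theta}\sim\|f\|_{H^\theta}+\|\jb x^\theta f\|_2$. The embedding $\HH^1\subset\HH^\theta$ is compact for $\theta<1$. By Mehler's formula, the kernel of $e^{itH}$ has modulus $(2\pi|\sin2t|)^{-d/2}$, and $S=e^{-\eta H}$ is a contraction on every $L^r$. The relations $[H,\partial_j]=-2x_j$ and $[H,x_j]=-2\partial_j$ give
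\begin{equation}\label{comm}
\partial_jS=S(\cosh2\eta\,\partial_j-\sinh2\eta\,x_j),\qquad x_jS=S(\cosh2\eta\,x_j-\sinh2\eta\,\partial_j).
\end{equation}
The projector $\Pi_M$ has rank $O(M^{2d})$, and $D^k\Pi_M$ has norm $O(M^k)$ on $L^2$. So its Hilbert--Schmidt norm is $O(M^{k+d})$. By the Gagliardo--Nirenberg inequality, its norm from $L^2$ to $L^\infty$ is $O(M^{k+d/2})$.

The next lemma is a weighted form of the local smoothing effect of \cite{YZ}.

\begin{lemma}\label{smooth}
We have $\|\jb x^{-2}e^{-itH}f\|_{L^2((0,\pi);H^{5/4})}\les\|f\|_{\HH^{3/4}}$.
\end{lemma}

\begin{proof}
Let $Hf=\lambda^2f$ and $a=\jb x$. The commutator of $H$ with $2\nabla a\cdot\nabla+\Delta a$ has zero expectation in $f$, that is,
\[
4\int\nabla^2a(\nabla f,\nabla\bar f)=\int(\Delta^2a+4x\cdot\nabla a)|f|^2\les\lambda\|f\|_2^2 .
\]
Since $\nabla^2a\ge\jb x^{-3}$, we get $\|\jb x^{-2}f\|_{H^1}\les\lambda^{1/2}\|f\|_2$. Each $\partial_jf$ is a sum of two eigenfunctions with eigenvalues $\lambda^2\pm2$ and norms $O(\lambda\|f\|_2)$. Hence $\|\jb x^{-2}f\|_{H^2}\les\lambda^{3/2}\|f\|_2$. By interpolation, $\|\jb x^{-2}f\|_{H^{5/4}}\les\lambda^{3/4}\|f\|_2$. For general $f$, apply Parseval's identity in $t$.
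\end{proof}

\section{The lens transform}\label{lens}

For $t\in I$ and $\tau=\frac12\tan2t$, set
\[
v(t,x)=\varrho^{-\frac d2}\,u\Big(\tau,\frac x\varrho\Big)e^{-\frac i2|x|^2\tan2t},\qquad\varrho=\cos2t=(1+4\tau^2)^{-\frac12}.
\]
A direct computation, as in \cite{BTT,Lat}, shows that $u$ solves \eqref{NLS} if and only if $v$ solves \eqref{HNLS}. The transform also maps $e^{i\tau\Delta}f$ to $e^{-itH}f$, so that
\begin{equation}\label{conj}
e^{-i\tau\Delta}u(\tau)=e^{itH}v(t).
\end{equation}
Moreover $\|u(\tau)\|_r=\varrho^{d(\frac12-\frac1r)}\|v(t)\|_r$. Hence the transform preserves the classes $\mathcal X$ and the Strichartz estimates. Finally, $xe^{i\tau\Delta}=e^{i\tau\Delta}(x-2i\tau\nabla)$. By interpolation, $e^{i\tau\Delta}$ is strongly continuous on $\HH^\theta$, with norm $O(\jb\tau^\theta)$, for $0\le\theta\le1$.

\end{document}
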